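\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\cP{\mathcal{P}}
\newcommand\one{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Exponential lower bounds for aspherical triangulations]{Exponential lower bounds for triangulations \\ of tori and aspherical manifolds}
\author{Claude}
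\date{Autonomous unpublished manuscript}

\begin{abstract}
The $d$-dimensional torus can be triangulated with $2^{d+1}-1$ vertices, whereas the classical lower bound on the number of vertices is quadratic in $d$. For real projective spaces, which obey the same lower bound, triangulations of subexponential size are known to exist.

We prove that tori have no such triangulations. More generally, every triangulation of a closed aspherical $d$-manifold has more than $e^{(d-3)/13}$ vertices, and has that many in the closed star of a single vertex. The smallest triangulation of the $d$-torus therefore has $e^{\Theta(d)}$ vertices. The proof applies Morse theory to an \emph{entropy functional} on probability measures carried by the edges of a complex. The same method bounds the cohomological dimension of a group by the logarithm of the vertex degree of a finite classifying space, and gives an exponential form of Lebesgue's covering theorem.
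\end{abstract}

\maketitle \thispagestyle{empty}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

How many vertices are needed to triangulate a given manifold? This is one of the basic questions of combinatorial topology (see the survey \cite{Lut}), and the torus $T^d$ and the real projective space $\R P^d$ are two of its standard test cases. In \cite{KL88}, K\"uhnel and Lassmann triangulated $T^d$ with $2^{d+1}-1$ vertices, and K\"uhnel gave a triangulation of $\R P^d$ of the same size. In the other direction, Arnoux and Marin showed in \cite{AM91} that a nonzero product of $d$ cohomology classes of degree one forces at least $(d+1)(d+2)/2$ vertices. This applies to both families. Further estimates in terms of cohomology were obtained in \cite{Mur15,GMP20}. To our knowledge, the published lower bounds for the torus are all polynomial in $d$.

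In \cite{AAK22}, Adiprasito, Avvakumov and Karasev constructed triangulations of $\R P^d$ with $e^{O(\sqrt d \log d)}$ vertices. It follows that neither cup length nor essentiality in the sense of \cite{Gro83} can force exponentially many vertices, and one may ask whether the torus also has small triangulations. Some related quantities are better understood. A triangulation of $T^d$ has at least $2^d$ simplices of top dimension \cite{AK}, but this is compatible with a polynomial number of vertices. The fundamental group alone forces very little, since there are complexes with fundamental group $\Z^d$ and $O(d)$ vertices \cite{FS}.

Another line of work relates the number of vertices to the \emph{systole}, the length of a shortest noncontractible edge loop. Adapting the minimal hypersurface method of \cite{Gut10,Pap20}, Avvakumov, Balitskiy, Hubard and Karasev proved in \cite{ABHK} that a $d$-essential complex of systole $s$ has at least $\binom{d+\lfloor s/2\rfloor}{d}$ vertices. This is exponential when $s$ is comparable to $d$. A triangulated torus may have systole $3$, however. Passing to a cover makes the systole as large as we like, but it multiplies the number of vertices by the degree of the cover.

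What does not grow in a cover is the maximal number $\Delta$ of neighbours of a vertex. Our main technical result is an estimate that depends on $\Delta$ alone. We show that the inclusion of a finite complex $X$ into its Rips complex of radius $500\log(\Delta+1)$ factors, up to homotopy, through a complex of dimension less than $13\log(\Delta+1)+2$ (see Theorem~\ref{theo:factorization}). We apply this to cycles far out in the universal cover of a finite aspherical complex $X$, and obtain
\[
  \cd \pi_1(X) < 13\log(\Delta+1)+3
\]
(see Theorem~\ref{theo:cd}). In particular, the least number $v(T^d)$ of vertices in a triangulation of the torus satisfies
\[
  e^{(d-3)/13} < v(T^d) \le 2^{d+1}-1 .
\]
This determines $\log v(T^d)$ up to a constant factor. The lower bound holds for every closed aspherical $d$-manifold, with no hypothesis on its fundamental group (see Corollary~\ref{cor:manifolds}).

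The intermediate complex is a sublevel set of a smooth function. Its variable is a symmetric probability measure on the edges of $X$, which one may think of as a reversible random walk. The leading term of the function is minus the entropy of one step of the walk, and this term ranges over an interval of length $\log(\Delta+1)$. We add a penalty for the second eigenvalue of the walk, with weight proportional to $\log(\Delta+1)$. On the sublevel set the walk then has a spectral gap, which makes the entropy terms convex. The penalty is not convex, but at a critical point the concave part of its Hessian has trace $O(\log(\Delta+1))$. This bounds the Morse index.

Several of the ingredients are familiar from other settings. Bounding a homotopy dimension by bounding Morse indices is the method of Andreotti and Frankel \cite{AF59}. The contradiction in the universal cover is a form of Gromov's filling radius argument \cite{Gro83}. Spectral bounds on correlations are used to control probability measures in the theory of spectral independence \cite{ALO}, and perturbations of entropy of low complexity are studied in \cite{Eld18}. The logarithmic barriers come from semidefinite programming \cite{NN94}.

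We do not determine the base of the exponential. In particular, we leave open whether the triangulations of \cite{KL88} are minimal, and we have not tried to optimize the constant $13$. It would also be interesting to know whether some sequence of closed aspherical manifolds can be triangulated with $c^d$ vertices for a constant $c<2$.

Section~\ref{sec:background} fixes notation and recalls the results that we quote from Morse theory and group cohomology. The entropy functional is defined in Section~\ref{sec:functional}, where we estimate its sublevel sets and its Hessian. In Section~\ref{sec:factorization} we deduce the factorization theorem. The applications to aspherical complexes, to coverings of Euclidean space and to systoles are given in Section~\ref{sec:applications}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Simplicial complexes and their Rips complexes}
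\label{sec:background}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we collect the definitions and standard facts used later. All logarithms are natural. We identify a point of a simplicial complex $X$ with a probability vector on its vertex set that is supported on a simplex. The \emph{degree} of a vertex is the number of its neighbours. The \emph{distance} between two vertices is the least length of an edge path joining them, and is infinite if there is no such path. We write $B(u,j)$ for the set of vertices at distance at most $j$ from $u$.

\begin{definition}[Rips complex]
  For a real number $R \ge 1$, the \emph{Rips complex} $P_R(X)$ has the same vertices as $X$. Its simplices are the nonempty finite sets of vertices whose pairwise distances in $X$ are at most $R$.
\end{definition}

Thus $X$ is a subcomplex of $P_R(X)$. If $Y$ is a subcomplex of $X$, then distances in $Y$ are at least as large as distances in $X$, and so $P_R(Y) \subseteq P_R(X)$.

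\begin{definition}[Entropy]
  The \emph{entropy} of a finite probability vector $x=(x_u)$ is $H(x) = -\sum_u x_u \log x_u$, where $0\log 0=0$. For a set $B$ of indices, we put $x(B)=\sum_{u \in B} x_u$.
\end{definition}

Recall that $H$ is continuous and nonnegative, that $H(x) \le \log k$ if $x$ has at most $k$ nonzero entries, and that $\max_u x_u \ge e^{-H(x)}$. For real symmetric matrices, $A \succ 0$ means that $A$ is positive definite. We let $\|A\|$ denote the operator norm, and $|g|$ the Euclidean norm of a vector $g$.

\begin{proposition}[{\cite[Th.~3.5]{Mil63}}] \label{prop:Morse}
  Let $f$ be a smooth function on a manifold $W$. Suppose that $f$ has no degenerate critical points and that $\{f \le b\}$ is compact for every $b \in \R$. Then $W$ is homotopy equivalent to a CW complex with one cell of dimension $k$ for each critical point of index $k$.
\end{proposition}

The conclusion also holds when $f$ takes values in $(-\infty,c)$ and $\{f \le b\}$ is compact for every $b<c$. To see this, compose $f$ with an increasing diffeomorphism $(-\infty,c) \to \R$.

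We write $\cd\Gamma$ for the cohomological dimension of a group $\Gamma$, and $H^*_c$ for cohomology with compact supports.

\begin{proposition}[{\cite[VIII.6.7 and VIII.7.5]{Bro82}}] \label{prop:cd}
  Suppose a group $\Gamma$ acts freely and cocompactly, by simplicial automorphisms, on a contractible simplicial complex $Z$. Then $\cd \Gamma$ is the largest $n$ such that $H^n_c(Z;\Z) \ne 0$.
\end{proposition}

It will be convenient to have field coefficients.

\begin{lemma} \label{lem:field}
  In the setting of Proposition~\ref{prop:cd}, let $n = \cd\Gamma$. Then $H^n_c(Z;\F) \ne 0$ for some field $\F$.
\end{lemma}

\begin{proof}
  The finitely supported integral cochains on $Z$ form a bounded complex of finitely generated free $\Z\Gamma$-modules, which is exact in degrees greater than $n$. Hence the $n$-cocycles form a direct summand of the $n$-cochains. So $A=H^n_c(Z;\Z)$ is a nonzero finitely generated $\Z\Gamma$-module. By the universal coefficient theorem, $H^n_c(Z;\F) \cong A \otimes_\Z \F$.

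  Suppose this vanishes for every prime field $\F$. Then the abelian group $A$ is torsion and divisible. Being torsion and finitely generated over $\Z\Gamma$, it has finite exponent. A divisible group of finite exponent is zero, which is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The entropy functional}
\label{sec:functional}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we construct the function to which Morse theory will be applied. We show that its low sublevel sets consist of concentrated measures and contain only critical points of small index.

Fix an integer $\Delta \ge 1$ and a nonempty finite simplicial complex $X$ whose vertices all have degree at most $\Delta$. Let $V$ be its vertex set, let $N=|V|$, and let
\[
  E = \{(u,v) \in V \times V \ |\ u=v \text{ or } \{u,v\} \text{ is an edge of } X\}.
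\]
We use the constants
\[
  t = \log(\Delta+1), \quad \alpha = \frac1{39}, \quad \beta = 2t+\frac1{10}, \quad p = e^{-39t-4}, \quad r = \left\lceil \frac{39t+4}{\log(6/5)} \right\rceil ,
\]
which depend only on $\Delta$. We also use a parameter $\eta>0$, which will depend on $X$ and is always assumed to satisfy $\eta N \le p/20$. Since $\beta p<1$, this gives $\beta\eta N \le 1/20$.

\begin{definition}[Couplings]
  Let $\cP$ be the set of real symmetric $V \times V$ matrices $\mu$ whose entries sum to $1$, are positive on $E$, and are zero off $E$. The \emph{marginal} of $\mu \in \cP$ is the column vector $x$ with entries $x_u = \sum_v \mu_{uv}$. We put $D=\diag(x)$ and, for $\theta \in \R$,
  \[
    S = S(\mu,\theta) = \theta D + xx^T - \mu + \eta I .
  \]
  Let $\Omega = \{(\mu,\theta) \in \cP \times \R \ |\ \theta<1,\ S(\mu,\theta) \succ 0\}$.
\end{definition}

Throughout, $x$, $D$ and $S$ are regarded as functions of $(\mu,\theta)$. The set $\Omega$ is open in the affine span of $\cP \times \R$. At each point of $\Omega$ we have
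\begin{equation} \label{eq:gap}
  g^T \mu g \le \theta\, g^T D g + \eta |g|^2 \quad \text{for all } g \in \R^V \text{ with } x^Tg=0 .
\end{equation}
Up to the error term involving $\eta$, this says that $\theta$ bounds the second eigenvalue of the random walk $D^{-1}\mu$.

Let $\one$ be the vector of ones. On $\Omega$ we have $0<\one^T S \one = \theta+\eta N$, and so
\begin{equation} \label{eq:theta-lower}
  \theta > -\eta N > -1 .
\end{equation}
In particular, $\Omega$ is bounded. Each of the four summands of $S$ has operator norm at most $1$, so $\|S\| \le 4$ on $\Omega$.

\begin{definition}[Entropy functional]
  Define the smooth function $F : \Omega \to \R$ by
  \[
    F(\mu,\theta) = (1+\alpha)H(x) - H(\mu) + \beta\theta - \eta \sum_{(u,v) \in E} \log \mu_{uv} - \eta \log\det(S/4).
  \]
  Here $H(\mu)$ is the entropy of $\mu$ as a probability vector on $E$. We call the last two terms, with their signs, the \emph{barrier terms}. Both are nonnegative.
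\end{definition}

\begin{lemma} \label{lem:sublevel}
  If $F(\mu,\theta)<1/20$, then $\theta<1/2$ and $H(x) \le 39t+4$. Moreover, $\{F \le b\}$ is compact for every $b<1/20$.
\end{lemma}

\begin{proof}
  Each row of $\mu$ has at most $\Delta+1$ nonzero entries. Therefore
  \[
    H(\mu) = H(x) + \sum_{u \in V} x_u H\big( (\mu_{uv}/x_u)_{v} \big) \le H(x)+t ,
  \]
  and so $F \ge \alpha H(x) - t + \beta\theta$. Suppose $F<1/20$. Then $\beta\theta < t+1/20 = \beta/2$, so $\theta<1/2$. By \eqref{eq:theta-lower}, we also have
  \[
    \alpha H(x) < t + \tfrac1{20} + \beta\eta N \le t+\tfrac1{10},
  \]
  which gives the bound on $H(x)$.

  The first three terms of $F$ are bounded on $\Omega$. Hence both barrier terms are bounded on $\{F \le b\}$. It follows that on this set the entries $\mu_{uv}$, $(u,v) \in E$, and the determinant of $S$ are bounded away from zero. Since $\|S\| \le 4$, the least eigenvalue of $S$ is also bounded away from zero. As $\theta<1/2$ on the set, all its limit points lie in $\Omega$. It is thus closed and bounded.
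\end{proof}

\begin{lemma} \label{lem:ball}
  If $F(\mu,\theta)<1/20$, then $x(B(u,r))>1/2$ for some $u \in V$.
\end{lemma}

\begin{proof}
  Let $B \subseteq V$ and $q=x(B)$. Apply \eqref{eq:gap} to $g=\one_B-q\one$, where $\one_B$ is the indicator vector of $B$. We have
  \[
    x^Tg=0, \quad g^TDg=q(1-q), \quad g^T\mu g=\mu(B \times B)-q^2, \quad |g|^2 \le N .
  \]
  Since $\theta<1/2$, we obtain
  \[
    \mu\big((V \setminus B) \times B\big) = q-\mu(B \times B) \ge \tfrac12 q(1-q) - \eta N .
  \]
  If $p \le q \le 1/2$, the right side is at least $q/4-q/20=q/5$. The left side is at most the $x$-measure of the set of vertices outside $B$ that have a neighbour in $B$. Thus, for all $u \in V$ and $j \ge 0$,
  \[
    p \le x(B(u,j)) \le \tfrac12 \implies x(B(u,j+1)) \ge \tfrac65\, x(B(u,j)).
  \]

  By Lemma~\ref{lem:sublevel}, there is a vertex $u$ with $x_u \ge e^{-H(x)} \ge p$. If we had $x(B(u,r)) \le 1/2$, then $r$ applications of the implication would give $x(B(u,r)) \ge (6/5)^r p \ge 1$, a contradiction.
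\end{proof}

By the \emph{index} of a quadratic form we mean the largest dimension of a subspace on which it is negative definite. Hessians are taken with respect to the affine structure of $\Omega$. The next proposition is the main estimate of the paper.

\begin{proposition} \label{prop:index}
  Suppose that $F<1/20$ and $|\partial F/\partial\theta| \le 1/40$ at a point $(\mu,\theta) \in \Omega$. Then the Hessian of $F$ at this point has index less than $13t+2$.
\end{proposition}

\begin{proof}
  Let $\rho$ be a symmetric matrix that vanishes off $E$ and whose entries sum to zero. We let primes denote derivatives at $s=0$ along the line $s \mapsto (\mu+s\rho,\theta)$. These directions form a hyperplane in the tangent space of $\Omega$. Put
  \[
    \xi_u = \sum_v \rho_{uv}, \qquad g = D^{-1}\xi, \qquad w = D^{-1/2}\xi .
  \]
  Then $x'=\xi$, $x^Tg=0$ and $g^TDg=\xi^Tg=|w|^2$. Sums over $u,v$ below run over $(u,v) \in E$.

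  We first treat the entropy terms. We have
  \[
    H(x)'' = -|w|^2, \qquad -H(\mu)'' = \sum_{u,v} \frac{\rho_{uv}^2}{\mu_{uv}} .
  \]
  For every real $z$ we have $\rho_{uv}^2/\mu_{uv} \ge 2z\rho_{uv}-z^2\mu_{uv}$. Take $z=\frac23(g_u+g_v)$ and sum over $E$. Using the symmetry of $\rho$ and $\mu$, and then \eqref{eq:gap} with $\theta<1/2$, we get
  \begin{align*}
    \sum_{u,v} \frac{\rho_{uv}^2}{\mu_{uv}}
      &\ge \frac83\, \xi^Tg - \frac89 \left( g^TDg + g^T\mu g \right) \\
      &\ge \frac83 |w|^2 - \frac89 \left( \frac32 |w|^2 + \eta|g|^2 \right)
       = \frac43 |w|^2 - \frac89\, \eta |g|^2 .
  \end{align*}
  Since $\frac43-(1+\alpha)=\frac4{13}$, it follows that
  \begin{equation} \label{eq:Hess-entropy}
    \big( (1+\alpha)H(x)-H(\mu) \big)'' \ge \frac4{13}|w|^2 - \eta|g|^2 .
  \end{equation}

  Next, $g_u = \sum_v (\mu_{uv}/x_u)(\rho_{uv}/\mu_{uv})$ is a convex combination of the numbers $\rho_{uv}/\mu_{uv}$ in row $u$. Hence $g_u^2 \le \sum_v (\rho_{uv}/\mu_{uv})^2$, and the first barrier term satisfies
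  \begin{equation} \label{eq:Hess-barrier1}
    \Big( -\eta\sum_{u,v}\log\mu_{uv} \Big)'' = \eta \sum_{u,v} \frac{\rho_{uv}^2}{\mu_{uv}^2} \ge \eta|g|^2 .
  \end{equation}

  For the second barrier term, observe that $xx^T$ is the only summand of $S$ that is not affine in $\mu$. So $S''=2\xi\xi^T$. Define the positive definite matrix
  \[
    \Lambda = \eta\, D^{1/2} S^{-1} D^{1/2}.
  \]
  Then
  \begin{equation} \label{eq:Hess-barrier2}
    \big( -\eta\log\det S \big)'' = \eta \tr\big( (S^{-1/2}S'S^{-1/2})^2 \big) - \eta\tr(S^{-1}S'') \ge -2\, w^T\Lambda w .
  \end{equation}
  Adding \eqref{eq:Hess-entropy}, \eqref{eq:Hess-barrier1} and \eqref{eq:Hess-barrier2} gives
  \begin{equation} \label{eq:Hess}
    F'' \ge 2\, w^T \left( \tfrac2{13} I - \Lambda \right) w .
  \end{equation}

  It remains to use the derivative in $\theta$. We have
  \[
    \frac{\partial F}{\partial\theta} = \beta - \eta\tr(S^{-1}D) = \beta - \tr\Lambda ,
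  \]
  and so $\tr\Lambda \le \beta+1/40 = 2t+1/8$. Therefore the number $k$ of eigenvalues of $\Lambda$ greater than $2/13$, counted with multiplicity, is at most $13t+13/16$. The vector $w$ depends linearly on $\rho$. By \eqref{eq:Hess}, we have $F'' \ge 0$ whenever $w$ is orthogonal to the corresponding $k$ eigenvectors. Thus the Hessian is positive semidefinite on a subspace of codimension at most $k+1$ in the tangent space. Its index is at most $k+1<13t+2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Factorization through complexes of logarithmic dimension}
\label{sec:factorization}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we place a sublevel set of $F$ between $X$ and a Rips complex of $X$. We keep the notation of Section~\ref{sec:functional}.

Let $\mu^\circ \in \cP$ be the uniform measure on $E$, and put $\delta=\eta/12$. A point $y \in X$ is a probability vector supported on a simplex, so the matrix $yy^T$ vanishes off $E$. Hence we can define a continuous map
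\[
  \iota : X \to \cP \times \R, \qquad \iota(y) = \big( (1-\delta)\,yy^T + \delta\mu^\circ,\ 0 \big).
\]

\begin{lemma} \label{lem:iota}
  If $\eta$ is sufficiently small, then $\iota(X) \subseteq \Omega$ and $F \le 1/100$ on $\iota(X)$.
\end{lemma}

\begin{proof}
  Let $(\mu,0)=\iota(y)$. The marginal of $\mu$ is $x=(1-\delta)y+\delta x^\circ$, where $x^\circ$ is the marginal of $\mu^\circ$. Thus $|x-y| \le 2\delta$, and
  \[
    \|xx^T-\mu\| \le \|xx^T-yy^T\| + \|yy^T-\mu\| \le 4\delta+2\delta = \eta/2 .
  \]
  So all eigenvalues of $S = xx^T-\mu+\eta I$ are at least $\eta/2$, and $\iota(y) \in \Omega$.

  The sum of the barrier terms at $\iota(y)$ is at most
  \[
    \eta|E| \log(12|E|/\eta) + \eta N\log(8/\eta),
  \]
  which tends to zero with $\eta$. Entropy is uniformly continuous on a closed simplex. Hence, as $\eta \to 0$, the quantity $(1+\alpha)H(x)-H(\mu)$ converges uniformly in $y$ to
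  \[
    (1+\alpha)H(y)-H(yy^T) = (\alpha-1)H(y) \le 0 . \qedhere
  \]
\end{proof}

\begin{theorem} \label{theo:factorization}
  Let $X$ be a finite simplicial complex whose vertices have degree at most $\Delta$, where $\Delta \ge 1$. Put
  \[
    R = 500\log(\Delta+1), \qquad m = 13\log(\Delta+1)+2 .
  \]
  Then the inclusion $X \hookrightarrow P_R(X)$ factors, up to homotopy, through a CW complex of dimension less than $m$. In particular, for all integers $j \ge m$ and all coefficient groups, the map $H_j(X) \to H_j(P_R(X))$ is zero.
\end{theorem}

\begin{proof}
  Fix $\eta$ as in Lemma~\ref{lem:iota}. By Sard's theorem applied to $dF$, the function $F+\ell$ has no degenerate critical points for almost every linear function $\ell$. Since $\Omega$ is bounded, we can choose such an $\ell$ with $|\ell| \le 1/100$ on $\Omega$ and $|\partial\ell/\partial\theta| \le 1/40$. Let
  \[
    W = \{ (\mu,\theta) \in \Omega \ |\ (F+\ell)(\mu,\theta) < 1/40 \}.
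  \]
  Then $\iota(X) \subseteq W$, and $F<1/20$ on $W$.

  We first bound the homotopy dimension of $W$. For $b<1/40$, the set $\{F+\ell \le b\}$ is a closed subset of $\{F \le b+1/100\}$, and so it is compact by Lemma~\ref{lem:sublevel}. At a critical point of $F+\ell$ in $W$ we have $|\partial F/\partial\theta| \le 1/40$, and the Hessians of $F+\ell$ and $F$ agree. By Proposition~\ref{prop:index}, this critical point has index less than $m$. It follows from Proposition~\ref{prop:Morse} that $W$ is homotopy equivalent to a CW complex of dimension less than $m$.

  We now map $W$ to $P_R(X)$. Since $1/\log(6/5)<11/2$ and $t \ge \log 2$, we have
  \[
    r+1 \le 2r \le 429t+46 \le R .
  \]
  For $(\mu,\theta) \in W$ and $u \in V$, set
  \[
    a_u = \max\{ x(B(u,r))-\tfrac12,\ 0 \}.
  \]
  These numbers depend continuously on $\mu$, and by Lemma~\ref{lem:ball} they are not all zero. If $a_u$ and $a_v$ are both positive, then $B(u,r)$ meets $B(v,r)$, so $u$ and $v$ are at distance at most $2r$. Hence the formula
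  \[
    \kappa(\mu,\theta) = \frac{(a_u)_{u \in V}}{\sum_{u \in V} a_u}
  \]
  defines a continuous map $\kappa : W \to P_R(X)$.

  Finally, we compare $\kappa \circ \iota$ with the inclusion. Suppose $y \in X$ is supported on a simplex $\sigma$, and let $x$ be the marginal at $\iota(y)$. Then $x(\sigma) \ge 1-\delta>1/2$. So if $a_u>0$, the ball $B(u,r)$ meets $\sigma$, and $u$ is within distance $r+1$ of every vertex of $\sigma$. Thus the union of $\sigma$ and the support of $\kappa(\iota(y))$ is a simplex of $P_R(X)$. The linear homotopy from $y$ to $\kappa(\iota(y))$ therefore stays in $P_R(X)$.
\end{proof}

\begin{remark}
  The parameter $\eta$ and the manifold $W$ depend on $X$, but $R$ and $m$ depend only on $\Delta$. This is what allows us to apply the theorem to arbitrarily large pieces of an infinite complex.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
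\section{Lower bounds for aspherical complexes}
\label{sec:applications}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we derive the results announced in the introduction. As before, $\Delta \ge 1$, and $R$ and $m$ are the constants of Theorem~\ref{theo:factorization}.

\begin{theorem} \label{theo:cd}
  Suppose a group $\Gamma$ acts freely and cocompactly, by simplicial automorphisms, on a contractible simplicial complex $Z$ whose vertices have degree at most $\Delta$. Then
  \[
    \cd\Gamma < 13\log(\Delta+1)+3 .
  \]
\end{theorem}

\begin{proof}
  The group $\Gamma$ has the finite-dimensional classifying space $Z/\Gamma$, so it is torsion free. The stabilizer of a simplex of $P_R(Z)$ acts freely on a finite set of vertices. It is therefore finite, and hence trivial. Since $Z$ has bounded degree and finitely many orbits of vertices, $P_R(Z)$ has finitely many orbits of simplices.

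  Because $Z$ is contractible, we can extend its identity map, one orbit of simplices at a time, to a $\Gamma$-equivariant map
  \[
    \varphi : P_R(Z) \to Z .
  \]
  The image of each simplex is compact, and there are finitely many orbits. So there is an integer $L$ such that, for every simplex $\sigma$ of $P_R(Z)$ and every vertex $u$ of $\sigma$, the set $\varphi(\sigma)$ lies in the full subcomplex of $Z$ spanned by $B(u,L)$.

  Fix a vertex $o$. For $k \ge 0$, let $Z_k$ be the full subcomplex spanned by the vertices at distance greater than $k$ from $o$. We claim that, for every field $\F$ and every integer $j \ge m$,
  \begin{equation} \label{eq:pro-zero}
    H_j(Z_{k+L};\F) \to H_j(Z_k;\F) \quad \text{is the zero map.}
  \end{equation}
  Indeed, a $j$-cycle in $Z_{k+L}$ is supported on a finite subcomplex $Y \subseteq Z_{k+L}$. By Theorem~\ref{theo:factorization}, it bounds in $P_R(Y)$. Now $P_R(Y) \subseteq P_R(Z)$, the map $\varphi$ is the identity on $Y$, and $\varphi(P_R(Y)) \subseteq Z_k$ by the choice of $L$. So the cycle bounds in $Z_k$, which proves the claim.

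  Let $n=\cd\Gamma$ and suppose that $n-1 \ge m$. A cochain on $Z$ has finite support if and only if it vanishes on some $Z_k$. Since $Z$ is contractible and $n \ge 2$, we have
  \[
    H^n_c(Z;\F) = \varinjlim_k H^n(Z,Z_k;\F) \cong \varinjlim_k H^{n-1}(Z_k;\F).
  \]
  By the dual of \eqref{eq:pro-zero}, the last limit is zero for every field $\F$. This contradicts Lemma~\ref{lem:field}. Hence $n<m+1$.
\end{proof}

\begin{corollary} \label{cor:manifolds}
  Let $X$ be a finite simplicial complex homotopy equivalent to a closed connected aspherical manifold of dimension $d \ge 1$. Then the closed star of some vertex of $X$ has more than $e^{(d-3)/13}$ vertices. In particular, the least number $v(T^d)$ of vertices in a triangulation of the $d$-torus satisfies
  \[
    e^{(d-3)/13} < v(T^d) \le 2^{d+1}-1 .
  \]
\end{corollary}

\begin{proof}
  Let $\Delta$ be the maximal degree of a vertex of $X$. The universal cover of $X$ is contractible and has the same maximal degree, and $\cd\pi_1(X)=d$. Theorem~\ref{theo:cd} gives $\Delta+1>e^{(d-3)/13}$. The upper bound is the construction of \cite{KL88}.
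\end{proof}

\begin{remark}
  Only the homotopy type of $X$ is used in Corollary~\ref{cor:manifolds}. The lower bound therefore applies to triangulations that are not piecewise linear. By the nerve theorem, it also applies to the covering type of \cite{KW16}. The triangulations of $\R P^d$ in \cite{AAK22} show that ``aspherical'' cannot be weakened to ``essential''.
\end{remark}

Lebesgue's covering theorem implies that, in a locally finite cover of $\R^d$ by closed sets of bounded diameter, some point lies in $d+1$ of the sets. If we count the sets that meet a given one, the answer becomes exponential.

\begin{corollary} \label{cor:Lebesgue}
  Let $\mathcal U$ be a locally finite cover of $\R^d$, $d \ge 2$, by closed sets of diameter at most $1$. Suppose that each member of $\mathcal U$ meets at most $\Delta$ others. Then $\Delta+1>e^{(d-3)/13}$.
\end{corollary}

\begin{proof}
  Let $\Sigma$ be a sphere centred at the origin, of radius greater than $2R+2$. The nonempty sets $U \cap \Sigma$, $U \in \mathcal U$, are compact and finite in number. Enlarge them to open subsets of $\Sigma$ of diameter at most $2$, keeping disjoint pairs disjoint. The nerve $Y$ of this open cover has vertex degrees at most $\Delta$, and a partition of unity gives a map $f : \Sigma \to Y$.

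  For each vertex $U$ of $Y$, choose a point $z_U \in U \cap \Sigma$. Let $\psi : P_R(Y) \to \R^d$ be the map that is affine on simplices and sends $U$ to $z_U$. Adjacent vertices of $Y$ go to points at distance at most $2$. So the image of a simplex of $P_R(Y)$ has diameter at most $2R$ and meets $\Sigma$. Hence $\psi$ avoids the origin.

  We also have $|\psi(f(z))-z| \le 2$ for $z \in \Sigma$. Thus $\psi \circ f$ is homotopic in $\R^d \setminus \{0\}$ to the inclusion of $\Sigma$, and so is nonzero on $H_{d-1}$. It follows that $H_{d-1}(Y;\Z) \to H_{d-1}(P_R(Y);\Z)$ is nonzero. By Theorem~\ref{theo:factorization}, we have $d-1<m$.
\end{proof}

The order of growth in Corollary~\ref{cor:Lebesgue} is correct, since in the tiling of $\R^d$ by permutohedra each tile meets exactly $2^{d+1}-2$ others.

We end with a version for complexes that need not be aspherical. A connected complex $X$ is \emph{$n$-essential} if the classifying map $X \to K(\pi_1(X),1)$ cannot be deformed into the $(n-1)$-skeleton. We write $\sys X$ for its systole. When $\sys X$ is at least a constant multiple of $n$, the inequality of \cite{ABHK} gives exponentially many vertices in total. The next result finds exponentially many in a single star.

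\begin{corollary} \label{cor:systole}
  Let $X$ be a finite connected $n$-essential simplicial complex whose vertices have degree at most $\Delta$. Then
  \[
    \log(\Delta+1) \ge \min\left\{ \frac{n-2}{13},\ \frac{\sys X}{1500} \right\}.
  \]
\end{corollary}

\begin{proof}
  We may assume that $\sys X > 1500\log(\Delta+1) = 3R$. We extend the classifying map of $X$ over $P_R(X)$ as follows. Send each new edge to the image of a shortest edge path of $X$ with the same endpoints. The boundary of a new triangle then goes to the image of an edge loop of length at most $3R$, which is contractible. So the map extends over the new triangles. It extends over the higher simplices because the target is aspherical.

  By Theorem~\ref{theo:factorization} and cellular approximation, the classifying map of $X$ can now be deformed into a skeleton of dimension less than $m$. Since $X$ is $n$-essential, this forces $n<m$.
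\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
% References
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
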